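\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\triple}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Global regularity for the periodic gBO]{Modified energies for the periodic generalized Benjamin--Ono equation and global regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the generalized Benjamin--Ono equation on the torus, with any polynomial nonlinearity, persist as long as their energy norm is bounded, and that their Sobolev norms then grow at most polynomially. In particular the defocusing equations of all degrees are globally well-posed for large data. The result extends to all stronger dispersions up to KdV, and to slightly weaker ones.
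\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Benjamin--Ono equation and its conservation laws}
The Benjamin--Ono equation on $\T=\R/(2\pi\Z)$ can be written as
\[
\partial_t u=\partial_x(|D|u+u^2),
\]
where $u$ is real valued and $|D|$ is the Fourier multiplier with symbol $|n|$. It is completely integrable and has a conservation law at the level of $H^{k/2}$ for every integer $k\geq0$. Its smooth solutions are therefore global, with bounded Sobolev norms \cite{ABFS}. The flow extends to $L^2$ \cite{Mo}, and even to $H^s$ for $s>-\frac12$ \cite{GKT}.

\subsection{Generalized Benjamin--Ono models and their Cauchy theory}
No such hierarchy is available once the nonlinearity or the dispersion is changed. We study the Cauchy problem
\begin{equation}\label{gBO}
\begin{cases}
\partial_t u=\partial_x\big(|D|^\alpha u+f(u)\big),\qquad f(u)=\sum_{q=2}^d a_qu^q,\quad a_q\in\R,\\
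u(0,x)=u_0(x),\qquad x\in\T.
\end{cases}
\end{equation}
Our main interest is the generalized Benjamin--Ono (gBO) equation, which is the case $\alpha=1$. The case $\alpha=2$ is the generalized KdV equation. The flow preserves the $L^2$ norm and the Hamiltonian
\[
\mathcal H(u)=\frac12\int_\T\big(|D|^{\alpha/2}u\big)^2+\sum_{q=2}^d\frac{a_q}{q+1}\int_\T u^{q+1}.
\]
We call \eqref{gBO} \emph{defocusing} if $d$ is odd and $a_d>0$. In that case the two conserved quantities bound the norm of $u(t)$ in the energy space $H^{\alpha/2}$. The question is whether a bound in $H^{\alpha/2}$ prevents the formation of singularities.

On the line, gBO with a power nonlinearity can be solved locally in the energy space thanks to local smoothing \cite{KT,Ve}, so the answer is positive. See also \cite{CLS} for recent scattering results with fractional dispersion.

On the torus there is no local smoothing. Molinet and Ribaud \cite{MR} proved that gBO is locally well-posed in $H^1$, half a derivative above the energy. Guo, Lin and Molinet \cite{GLM} reached $H^{1/2}$ for the cubic nonlinearity. For higher powers, Kim and Schippa \cite{KS} obtained local well-posedness for $s\geq\frac34$, local a priori bounds for $s>\frac12$, and global existence for small data in the quartic case. For general $f$, the local theory of Molinet and Tanaka \cite{MT1,MT2} reaches the energy space, and so gives global solutions, when $\alpha\geq\frac43$. For the quadratic nonlinearity, Molinet, Pilod and Vento \cite{MPV} obtained global solutions for $\alpha>\frac23$. To our knowledge, global regularity for the periodic gBO equation has remained open for every degree $d\geq5$, even for small data or with the defocusing sign.

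We shall quote the following local theory. Set
\[
s_\alpha=\tfrac32\quad\text{if }0<\alpha<1,\qquad s_\alpha=\max\big(1-\tfrac\alpha4,\tfrac\alpha2\big)\quad\text{if }1\leq\alpha\leq2.
\]
If $s>s_\alpha$, then for every ball of $H^s$ there is $\tau>0$ such that each $u_0$ in the ball generates a unique solution in $C([0,\tau];H^s)$, which depends continuously on $u_0$. For $s>\frac32$ this is the classical energy method \cite{Ka,ABFS}. For $1\leq\alpha\leq2$ it is contained in \cite{MT2}. It is also classical that a solution with smooth datum can be continued smoothly as long as its $H^2$ norm is bounded. Our results on smooth solutions use only the classical part of this theory.

We fix some notation. The measure on $\T$ is normalized, $u=\sum_n\hat u(n)e^{inx}$, and
\[
\|u\|_{H^s}^2=\|u\|_{L^2}^2+\||D|^su\|_{L^2}^2,\qquad \|u\|_{\A}=\sum_n|\hat u(n)|.
\]
The dispersion relation is $\omega(\xi)=\xi|\xi|^\alpha$. The letters $K,M,N$ denote dyadic integers. We use a smooth Littlewood--Paley decomposition $\sum_{M\geq1}P_M=\mathrm{Id}$, where the symbol of $P_1$ is supported in $|n|\leq2$ and that of $P_M$ in $M/2\leq|n|\leq2M$ for $M\geq2$. Finally $x_+=\max(x,0)$.

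\subsection{Global regularity and growth of Sobolev norms}
Our main result answers the question above for gBO.

\begin{theorem}\label{main}
Let $\alpha=1$ and $s>\frac34$, and let $u\in C([0,T^*);H^s)$ be a maximal solution of \eqref{gBO} with $\sup_{t<T^*}\|u(t)\|_{H^{1/2}}\leq R$. Then $T^*=\infty$, and for every $\eps>0$ there is $C=C(f,s,R,\eps)$ such that
\begin{equation}\label{growth}
\|u(t)\|_{H^s}\leq C\|u_0\|_{H^s}+C(1+t)^{5(2s-1)+\eps},\qquad\forall t>0.
\end{equation}
In particular the defocusing gBO equation is globally well-posed in $H^s(\T)$ for every degree. For arbitrary $f$, all data in $H^s$ that are small in $H^{1/2}$ generate global solutions.
\end{theorem}

Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$. Polynomial bounds of the type \eqref{growth} go back to Bourgain \cite{B2}. They are usually derived from a local theory in the energy space, which is not available here.

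\subsection{Other dispersions}
The same proof fills the gap $1<\alpha<\frac43$. It also goes below $\alpha=1$, where the energy space no longer embeds in every $L^p$ with $p<\infty$.

\begin{theorem}\label{other}
For every $d\geq2$ there is $\alpha_d<1$ with the following property. Let $\alpha_d<\alpha\leq2$ and $s>s_\alpha$. Then all the statements of Theorem~\ref{main} hold, with $H^{1/2}$ replaced by $H^{\alpha/2}$ and the exponent in \eqref{growth} replaced by a finite number depending on $\alpha$ and $s$.
\end{theorem}

\subsection{Modified energies}
Both theorems follow from the next one. In the whole paper we set
\[
\delta=\tfrac1{10}\quad\text{if }\tfrac9{10}\leq\alpha\leq1,\qquad\delta=\tfrac{\alpha-1}3\quad\text{if }1<\alpha\leq2.
\]

\begin{theorem}\label{energy}
There is $C_0\geq d$, depending only on $d$, such that the following holds. Let $\frac9{10}\leq\alpha\leq2$ and $2s>\max(\alpha,1)$. There is a functional
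\[
\mathcal E_s(u)=\||D|^su\|_{L^2}^2+\mathcal R_s(u)
\]
such that:
\begin{itemize}
\item for every $u\in H^s$,
\begin{equation}\label{Rbound}
|\mathcal R_s(u)|\leq C(1+\|u\|_{\A})^{d-1}\|u\|_{H^{s-\alpha/2}}^2;\end{equation}
\item if $u$ is a smooth solution of \eqref{gBO} on $J=[t_0,t_1]$, with $|J|\leq1$ and $\sup_J\|u\|_{H^{\alpha/2}}\leq R$, and if
\begin{equation}\label{rcond}
2r\geq\alpha,\qquad 2r>2s-\delta+C_0(1-\alpha)_+,
\end{equation}
then, with $C=C(f,\alpha,s,r,R)$,
\begin{equation}\label{Gbound}
|\mathcal E_s(u(t_1))-\mathcal E_s(u(t_0))|\leq C\Big(1+\sup_J\|u\|_{\A}\Big)^{C_0}\sup_J\|u\|_{H^r}^2.
\end{equation}
\end{itemize}
\end{theorem}

The point is that one can take $r<s$. For $\alpha=1$ the energy barely fails to control $\|u\|_\A$, and the gain $s-r$ absorbs any power of this norm.

The idea behind Theorem~\ref{energy} is due to Planchon, Tzvetkov and Visciglia \cite{PTV}. For the periodic generalized KdV equation they correct the $H^k$ norm until the leading terms of its time derivative have at least \emph{five} differentiated factors, and they estimate these terms by the $L^6$ Strichartz inequality. They obtain growth bounds and quasi-invariant measures for a flow already known to be global. We use the same principle to prove global existence. Three changes are needed.

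First, the corrections in \cite{PTV} are found by integration by parts, whereas our dispersion is nonlocal. We use instead a convexity inequality (Lemma~\ref{five}). It shows that the resonant part of the energy flux carries the fifth largest frequency as a factor.

Second, Strichartz bounds on unit time intervals are not known for solutions that are controlled only in the energy space. Take $\alpha=1$, and suppose that the frequencies of size $N$ behave like free waves for a time $T$. If two of the five factors are estimated bilinearly and three in $L^6$, the relative rate of change of the energy at frequency $N$ is $(NT)^{-1/2}$. The usual time $T=N^{-1}$ gives no gain. After a gauge transform we reach $T=N^{-4/5}$, and this is the origin of $\delta=\frac1{10}$.

Third, our symbols are discontinuous, and the gauge transform does not preserve the usual Bourgain spaces. We expand the solution as an absolutely convergent sum of waves with shifted dispersion relations $\omega(n-m)$. Only pointwise bounds on the symbols are then needed.

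The other tools also have a history. Multilinear corrections of the energy were introduced in \cite{CKSTT}. Strichartz estimates on frequency dependent time intervals come from \cite{BGT,KoTz}. Such estimates, their bilinear versions and modified energies were applied to the periodic gBO equation in \cite{KS}, which is the closest earlier work; see also \cite{MT2,MPV}. The gauge transform is that of Tao \cite{Tao}, used on the torus in \cite{MR,GLM}. Its frequency dependent form for $\alpha\neq1$ is due to Herr, Ionescu, Kenig and Koch \cite{HIKK}.

\subsection{An informal conclusion}
Interactions of at most four waves move no energy to high frequencies, up to a change of the energy functional. Interactions of five or more waves do, but they are slow because a wave on the torus cannot refocus at every turn. We do not prove well-posedness in the energy space $H^{1/2}$ itself. We have not tried to optimize the exponent in \eqref{growth}, and our $\alpha_d$ is close to $1$.

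\subsection{Organization of the paper}
Section~\ref{disp} contains the space-time estimates. In Section~\ref{secE} we construct $\mathcal E_s$ and prove Theorem~\ref{energy}. Theorems~\ref{main} and~\ref{other} are deduced in Section~\ref{secmain}. Two linear estimates are derived in the Appendix.

\section{Dispersive estimates}\label{disp}

In this section $\frac9{10}\leq\alpha\leq2$ and $2s>\max(\alpha,1)$. We fix a smooth solution $u$ of \eqref{gBO} on a compact interval $J$, with $|J|\leq1$ and $\sup_J\|u\|_{H^{\alpha/2}}\leq R$, and we set
\[
\Lambda=1+\sup_J\|u\|_\A,\qquad Y_r=\sup_J\|u\|_{H^r}.
\]
Implicit constants may depend on $f,\alpha,s,r,R$. For $r>0$ we have the tame product estimate
\begin{equation}\label{tame}
\|v_1\cdots v_q\|_{H^r}\lesssim\sum_j\|v_j\|_{H^r}\prod_{k\neq j}\|v_k\|_{L^\infty}.
\end{equation}
In particular $\|f(u)\|_{H^r}\lesssim\Lambda^{d-1}Y_r$.

Let $\Gamma_p=\{(n_1,\dots,n_p)\in\Z^p:\sum n_j=0\}$. For a function $\Psi$ on $\Gamma_p$ we write
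\[
\mathcal M_p(\Psi;u)=\sum_{\Gamma_p}\Psi(n_1,\dots,n_p)\prod_{j=1}^p\hat u(n_j).
\]
We denote by $n_1^*\geq n_2^*\geq\cdots$ the numbers $|n_j|$ in decreasing order, with $n_j^*=0$ for $j>p$.

\begin{definition}
A function $\Psi$ on $\Gamma_p$ is \emph{admissible} if, for some $c>0$,
\begin{equation}\label{adm}
|\Psi|\lesssim(n_1^*)^{2s-\frac13}+(n_1^*)^{2s+1-\alpha}\,\mathbf 1_{\{n_3^*\geq c(n_1^*)^{1/4}\}}+(n_1^*)^{2s-\alpha}(n_4^*)^\alpha n_5^*.
\end{equation}
\end{definition}

The goal of the section is the following estimate.

\begin{proposition}\label{multi}
There is $C_0=C_0(d)\geq d$ such that, if $3\leq p\leq2d$, $\Psi$ is admissible and $r$ satisfies \eqref{rcond}, then
\[
\Big|\int_J\mathcal M_p(\Psi;u(t))\,dt\Big|\lesssim\Lambda^{C_0}Y_r^2.
\]
\end{proposition}

To a dyadic number $N$, which will be the largest frequency in an interaction, we attach the time
\[
T=N^{-4/5}\quad\text{if }\alpha\leq1,\qquad T=N^{-1}\quad\text{if }\alpha>1.
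\]
In both cases $TN^\alpha\geq1$. We write $X\lessapprox X'$ if, for every $\eps>0$,
\[
X\leq C_\eps N^\eps\big(\Lambda N^{(1-\alpha)_+}\big)^{C}X',
\]
where \emph{the exponent $C$ depends only on $d$}. The next two linear estimates are proved in the Appendix.

\begin{lemma}\label{linear}
If $\hat\varphi$ is supported in $[-3N,3N]$, then
\begin{equation}\label{L6}
\|e^{it\omega(D)}\varphi\|_{L^6([-1,1]\times\T)}\lessapprox\|\varphi\|_{L^2}.
\end{equation}
If $\alpha\leq1$, $K\geq2$ and $I$ is an interval with $|I|\leq K^{-1}$, then for every $\varphi\in L^2$
\begin{equation}\label{L4}
\|e^{it\omega(D)}P_K\varphi\|_{L^4(I;L^\infty)}\lesssim K^{\frac{1-\alpha}4}\|P_K\varphi\|_{L^2}.
\end{equation}
\end{lemma}

For a $C^1$ function $c$ on a compact interval $I$ we set $|c|_I=\sup_I|c|+\int_I|c'|$. This norm is submultiplicative. If $|I|\leq T$, an integration by parts gives
\begin{equation}\label{osc}
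\Big|\int_Ic(t)e^{it\Theta}dt\Big|\lesssim\frac{T\,|c|_I}{1+T|\Theta|},\qquad\Theta\in\R.
\end{equation}

\begin{definition}
A \emph{wave} on $I$ with \emph{shift} $m\in\Z$ is a function on $I\times\Z$ of the form $a(t,n)=c(t,n)e^{it\omega(n-m)}$. Its \emph{size} is $\big(\sum_n|c(\cdot,n)|_I^2\big)^{1/2}$.
\end{definition}

By Minkowski's inequality, the size is at most
\begin{equation}\label{size}
\|a\|_{L^\infty(I;\ell^2)}+2\big\|(\partial_t-i\omega(n-m))a\big\|_{L^1(I;\ell^2)}.
\end{equation}
Proposition~\ref{multi} is a consequence of a decomposition of the solution into waves and of a counting lemma.

\begin{proposition}\label{decomp}
Let $I\subset J$ be a compact interval with $|I|\leq T$. There is a function $B:I\to\R$ such that $\tilde u(t,x)=u(t,x-B(t))$ has the following property. For every $M\leq N$ and $r\geq\frac\alpha2$, the function $\widehat{P_M\tilde u}(t,n)$ is a countable sum of waves on $I$. These waves vanish outside the frequency range of $P_M$, their shifts satisfy $|m|\leq N/200$, and the sum of their sizes is $\lessapprox M^{-r}Y_r$.
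\end{proposition}

Let $c_1,\dots,c_p$ be nonnegative sequences supported in $[-2N,2N]$. We say that $\{j,k\}$ is a \emph{separated pair} if there are intervals $A_j,A_k\subset[0,2N]$, at distance at least $N/48$, such that $|n|\in A_j$ on the support of $c_j$ and $|n|\in A_k$ on the support of $c_k$. For a set $E$ of one, two or three indices we put
\[
\theta(E)=
\begin{cases}
1&\text{if $|E|=1$ or $E$ is a separated pair},\\
T^{-1/4}&\text{if $E$ is any other pair},\\
T^{-1/2}&\text{if $|E|=3$}.
\end{cases}
\]

\begin{lemma}\label{count}
Let $m_1,\dots,m_p$ be integers with $|m_j|\leq N/200$, and set
\begin{equation}\label{Q}
Q=\sum_{\Gamma_p}\frac{c_1(n_1)\cdots c_p(n_p)}{1+T\big|\sum_j\omega(n_j-m_j)\big|}.
\end{equation}
If $E,E'$ are disjoint sets of one, two or three indices, then
\[
Q\lessapprox\theta(E)\theta(E')\prod_{j\in E\cup E'}\|c_j\|_{\ell^2}\prod_{j\notin E\cup E'}\|c_j\|_{\ell^1}.
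\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{multi}]
We decompose each factor dyadically. The right side of \eqref{adm} is symmetric, so we may assume that the dyadic frequencies satisfy $N=M_1\geq M_2\geq\dots\geq M_p$. The contribution vanishes unless $M_2\gtrsim N$. We shall prove
\begin{equation}\label{block}
\Big|\int_J\sum_{\Gamma_p}\Psi\prod_j\widehat{P_{M_j}u}(t,n_j)\,dt\Big|\lessapprox N^{2s-\delta-2r}Y_r^2.
\end{equation}
There are $O((\log2N)^{p-1})$ choices of $M_2,\dots,M_p$. Hence \eqref{block} can be summed under \eqref{rcond}, provided $C_0$ is large in terms of $d$. The case $N=1$ is trivial, so let $N\geq2$.

Divide $J$ into $O(T^{-1})$ intervals $I$ of length at most $T$. On each of them the integrand is unchanged if $u$ is replaced by $\tilde u$, because $\sum n_j=0$. Apply Proposition~\ref{decomp} with exponent $r$ to the first two factors and with exponent $\frac\alpha2$ to the others, and then use \eqref{osc}. The factor $T$ in \eqref{osc} compensates for the number of intervals. It is therefore enough to show that
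\begin{equation}\label{goal}
(\sup|\Psi|)\,Q\lessapprox N^{2s-\delta},
\end{equation}
where the supremum is over the dyadic block, each $c_j$ is supported in the frequency range of $P_{M_j}$, and
\[
\|c_1\|_{\ell^2},\ \|c_2\|_{\ell^2}\leq1,\qquad\|c_j\|_{\ell^2}\leq M_j^{-\alpha/2}\quad(j\geq3).
\]
For $j\geq3$ we then have $\|c_j\|_{\ell^1}\lesssim M_j^{(1-\alpha)/2}\lessapprox1$. On the block, $n_j^*\leq2M_j$ and $n_1^*\geq N/2$. After splitting $\Psi$, we may assume that it is bounded by one of the three terms in \eqref{adm}.

\smallskip
\emph{First case: $|\Psi|\lesssim N^{2s-1/3}$.} We use Lemma~\ref{count} with $E=\{1\}$ and $E'=\{2\}$. This gives $Q\lessapprox1$, and \eqref{goal} follows since $\delta\leq\frac13$.

\smallskip
\emph{Second case: $|\Psi|\lesssim N^{2s+1-\alpha}$ and $M_3\gtrsim N^{1/4}$.} If $\alpha>1$, the bound $Q\lessapprox1$ is again enough. If $\alpha\leq1$, then $|\Psi|\lessapprox N^{2s}$ and we take $E=\{2\}$, $E'=\{1,3\}$. When $M_3\leq N/8$ the pair $E'$ is separated, and $Q\lessapprox M_3^{-1/2}\lesssim N^{-1/8}$. Otherwise $Q\lessapprox T^{-1/4}N^{-1/2}=N^{-3/10}$.

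\smallskip
\emph{Third case: $p\geq5$ and $|\Psi|\lesssim N^{2s-\alpha}M_4^\alpha M_5$.} Suppose first that $p\geq6$ and $M_6>N/(8p)$. With $E=\{1,2,3\}$ and $E'=\{4,5,6\}$ we get
\[
(\sup|\Psi|)\,Q\lessapprox N^{2s+1-2\alpha}\,T^{-1}.
\]
This is $\lessapprox N^{2s-1/5}$ if $\alpha\leq1$, and it equals $N^{2s-2(\alpha-1)}$ if $\alpha>1$.

Suppose now that $p=5$ or $M_6\leq N/(8p)$. Then on the block
\begin{equation}\label{smallsum}
|n_1+\dots+n_5|<N/4.
\end{equation}
Cut $[0,2N]$ into $96$ intervals of length $N/48$, and split $c_1,\dots,c_5$ according to the interval containing $|n|$. We claim that every choice of pieces which contributes to $Q$ contains a separated pair. Otherwise $|n_2|,\dots,|n_5|$ all differ from $|n_1|$ by at most $N/16$. A sum of five signs is not zero, so
\[
|n_1+\dots+n_5|\geq|n_1|-4\cdot\frac N{16}\geq\frac N4,
\]
which contradicts \eqref{smallsum}. Let $E$ be a separated pair and let $E'$ be its complement in $\{1,\dots,5\}$. Using $M_4\leq M_3$ and $\alpha\leq2$, we obtain
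\[
(\sup|\Psi|)\,Q\lessapprox N^{2s-\alpha}M_4^\alpha M_5\,(M_3M_4M_5)^{-\alpha/2}\,T^{-1/2}\leq N^{2s+1-\frac{3\alpha}2}\,T^{-1/2}.
\]
This is $\lessapprox N^{2s-1/10}$ if $\alpha\leq1$, and it equals $N^{2s-3(\alpha-1)/2}$ if $\alpha>1$. So \eqref{goal} holds in all cases.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{count}]
For $n,l\in\Z$, let $S_E(n,l)$ be the sum of $\prod_{j\in E}c_j(n_j)$ over the tuples $(n_j)_{j\in E}$ such that
\[
\sum_{j\in E}n_j=n,\qquad T\sum_{j\in E}\omega(n_j-m_j)\in[l,l+1).
\]
It vanishes unless $|l|\lesssim N^3$. Fix the frequencies $n_j$ with $j\notin E\cup E'$. The sum over the remaining frequencies in \eqref{Q} is at most a constant times
\[
\sum_{n,l,l'}\frac{S_E(n,l)\,S_{E'}(n_0-n,l')}{1+|l+l'+y|}\lesssim\log(2N)\,\|S_E\|_{\ell^2}\|S_{E'}\|_{\ell^2},
\]
where $n_0$ and $y$ depend on the fixed frequencies. Here we used Schur's test in $(l,l')$ and the Cauchy--Schwarz inequality in $n$. It remains to prove
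\begin{equation}\label{SE}
\|S_E\|_{\ell^2}\lessapprox\theta(E)\prod_{j\in E}\|c_j\|_{\ell^2}.
\end{equation}
This is obvious if $|E|=1$.

Let $E=\{j,k\}$ be a separated pair, and fix $n$. The set of real $\xi$ with $|\xi|\in A_j$ and $|n-\xi|\in A_k$ is a union of at most four intervals. On this set the numbers $|\xi-m_j|$ and $|n-\xi-m_k|$ lie in $[0,3N]$ and differ by at least $N/100$. Since $\omega'(\xi)=(1+\alpha)|\xi|^\alpha$, the derivative of
\[
\xi\mapsto T\big(\omega(\xi-m_j)+\omega(n-\xi-m_k)\big)
\]
has modulus $\gtrsim TN^\alpha\geq1$ there. So each $S_E(n,l)$ has $O(1)$ terms, and \eqref{SE} follows from the Cauchy--Schwarz inequality.

In the remaining cases, set $w_j=\sum_nc_j(n)e^{i(nx+t\omega(n-m_j))}$. The Fourier transform of $(1-|t|)_+$ is nonnegative, and it is at least $\frac12$ on $[-1,1]$. All the coefficients are nonnegative, so expanding the square gives
\[
T\|S_E\|_{\ell^2}^2\leq2\int_\R\Big(1-\frac{|t|}T\Big)_+\int_\T\Big|\prod_{j\in E}w_j\Big|^2dx\,dt.
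\]
The function $e^{-im_jx}w_j$ is a free solution with frequencies in $[-3N,3N]$. By \eqref{L6}, its $L^6$ norm on $[-T,T]\times\T$ is $\lessapprox\|c_j\|_{\ell^2}$. Its $L^2$ norm there is $(2T)^{1/2}\|c_j\|_{\ell^2}$, so its $L^4$ norm is $\lessapprox T^{1/8}\|c_j\|_{\ell^2}$. H\"older's inequality now gives \eqref{SE} for $|E|=2$ and $|E|=3$.
\end{proof}

\subsection{The gauge transform and proof of Proposition~\ref{decomp}}
If $\alpha>1$ we take $B=0$ and regard $\widehat{P_Mu}$ as a single wave with shift $0$. By \eqref{size} and \eqref{tame}, its size is
\begin{equation}\label{trivial}
\lesssim(1+TM\Lambda^{d-1})M^{-r}Y_r,
\end{equation}
and $TM\leq1$. From now on $\alpha\leq1$ and $T=N^{-4/5}$.

Let $M_0$ be the dyadic number with $T^{-1}\leq M_0<2T^{-1}$. We set $\beta(t)=\int_\T f'(P_{\leq M_0}u)\,dx$ and take for $B$ a primitive of $\beta$. Translations change neither $\beta$ nor any of our norms. Writing $u$ for $\tilde u$, we have
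\begin{equation}\label{transl}
\partial_tu=i\omega(D)u+\partial_x\big(f(u)-\beta u\big),\qquad|\beta|\lesssim\Lambda^{d-1}.
\end{equation}
The bound \eqref{trivial} still holds, and it settles the case $M\leq8dM_0$. So let $8dM_0<M\leq N$. Since $u$ is real and $\omega$ is odd, it suffices to treat $v=P_M^+u$, the positive frequency part of $P_Mu$. We put
\[
U=P_{\leq M_0}u,\qquad h=u-U,\qquad g=f'(U)-\beta.
\]

\smallskip
\emph{First step: the high frequencies are small on average.} Let $K>M_0$, and divide $I$ into $O(TK)$ intervals $I'$ of length at most $K^{-1}$. Duhamel's formula for \eqref{transl}, together with \eqref{L4} and \eqref{tame}, gives
\[
\|P_Ku\|_{L^4(I';L^\infty)}\lesssim\Lambda^{d-1}K^{\frac{1-\alpha}4-\frac\alpha2}.
\]
By H\"older's inequality in time, $\|P_Ku\|_{L^1(I;L^\infty)}\lesssim\Lambda^{d-1}TK^{\frac12-\frac{3\alpha}4}$. Summing over $K$ we find
\begin{equation}\label{hsmall}
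\|h\|_{L^1(I;L^\infty)}\lessapprox TM_0^{-1/4}\leq N^{-1}.
\end{equation}

\smallskip
\emph{Second step: the equation for $v$.} Write $f(u)=f(U)+f'(U)h+h^2f_2(U,h)$, where $f_2$ is a polynomial. The frequencies of $f(U)$ and $f'(U)$ are at most $2dM_0<M/4$. Hence $P_M^+f(U)=0$, $P_M^+h=v$, and
\begin{equation}\label{veq}
\partial_tv=i\omega(D)v+g\,\partial_xv+F,\qquad F=[\partial_xP_M^+,f'(U)]h+\partial_xP_M^+\big(h^2f_2(U,h)\big).
\end{equation}
The symbol of $\partial_xP_M^+$ is Lipschitz uniformly in $M$, and the commutator involves only frequencies of $h$ larger than $M/4$. Its $L^2$ norm is therefore $\lesssim M_0\Lambda^{d-1}M^{-r}Y_r$. By \eqref{tame}, the $L^2$ norm of the last term is $\lesssim M\Lambda^{d-2}\|h\|_{L^\infty}M^{-r}Y_r$. Since $TM_0\leq2$ and $M\leq N$, \eqref{hsmall} yields
\begin{equation}\label{Fbound}
\|F\|_{L^1(I;L^2)}\lessapprox M^{-r}Y_r.
\end{equation}

\smallskip
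\emph{Third step: bounds for the gauge.} Let $G$ be the primitive of $g$ with zero mean. It is a real trigonometric polynomial of degree $O(M_0)$, and $\|G\|_\A\leq\|g\|_\A\lesssim\Lambda^{d-1}$. We claim that
\begin{equation}\label{Gt}
\|\partial_tG\|_\A\lessapprox M_0.
\end{equation}
Indeed $\partial_tU=\partial_x\mu$ with $\mu=|D|^\alpha U+P_{\leq M_0}f(u)-\beta U$, so
\[
\partial_tf'(U)=\partial_x\big(f''(U)\mu\big)-f'''(U)\,\mu\,\partial_xU.
\]
For the first term we use $\|f''(U)\mu\|_\A\lessapprox M_0$. For the second we use $\|\mu\|_{L^2}\lessapprox M_0^{\alpha/2}$ and $\|\partial_xU\|_{L^2}\lesssim M_0^{1-\alpha/2}$. They show that its $L^1$ norm, and hence each of its Fourier coefficients, is $\lessapprox M_0$. Dividing by $|n|$ and summing over $0<|n|\lesssim M_0$ costs a logarithm. This proves \eqref{Gt}.

Let $\kappa_0=2N^{1-\alpha}$, and set $\Phi_\kappa=e^{i\kappa G}$ for $|\kappa|\leq\kappa_0$. For families of functions of $x$ indexed by $\kappa$ we use the submultiplicative norm
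\[
\triple{\Phi}=\sum_m\sup_{|\kappa|\leq\kappa_0}|\hat\Phi_\kappa(m)|.
\]
We have $\|\Phi_\kappa\|_\A\lesssim\|\Phi_\kappa\|_{H^1}\lessapprox1$. Since $\Phi_0=1$ and $\partial_\kappa\Phi_\kappa=iG\Phi_\kappa$, it follows that
\[
\triple{\Phi}\leq1+\int_{-\kappa_0}^{\kappa_0}\|G\|_\A\|\Phi_\kappa\|_\A\,d\kappa\lessapprox1.
\]
We now differentiate the identities $\partial_x\Phi_\kappa=i\kappa g\Phi_\kappa$ and $\partial_t\Phi_\kappa=i\kappa(\partial_tG)\Phi_\kappa$ in $x$. Each derivative falling on $g$ or $\partial_tG$ costs $O(M_0)$. Hence, uniformly on $I$,
\begin{equation}\label{Phi}
\triple{\partial_x^j\Phi}\lessapprox M_0^{(j-1)_+},\qquad\triple{\partial_x^j\partial_t\Phi}\lessapprox M_0^{j+1},\qquad0\leq j\leq15.
\end{equation}
Integrating in time and using $TM_0\leq2$, we see that $\gamma(m)=\sup_{|\kappa|\leq\kappa_0}|\hat\Phi_\kappa(\cdot,m)|_I$ satisfies
\begin{equation}\label{gamma}
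\sum_m(1+|m|)^j\gamma(m)\lessapprox M_0^j,\qquad0\leq j\leq15.
\end{equation}

\smallskip
\emph{Fourth step: the decomposition.} For $M/2\leq n\leq2M$ let $\kappa(n)=n/\omega'(n)$, which lies in $(0,\kappa_0]$. (For $\alpha=1$ it equals $\frac12$.) We take the $n$-th Fourier coefficient of the identity $v=\Phi_{-\kappa(n)}\Phi_{\kappa(n)}v$ and get
\begin{equation}\label{expand}
\hat v(t,n)=\sum_m\hat\Phi_{-\kappa(n)}(t,m)\,W_m(t,n),\qquad W_m(t,n)=\sum_l\hat\Phi_{\kappa(n)}(t,l)\,\hat v(t,n-m-l).
\end{equation}
For other values of $n$ all these terms are set to zero. By Young's inequality, $\|W_m(t)\|_{\ell^2}\leq\triple{\Phi}\,\|v\|_{L^2}\lessapprox M^{-r}Y_r$.

Write $\kappa=\kappa(n)$ and $k=n-m-l$. From \eqref{veq} and $\widehat{g\Phi_\kappa}(l)=l\,\hat\Phi_\kappa(l)/\kappa$ we obtain
\[
\big(\partial_t-i\omega(n-m)\big)W_m(n)=\sum_l\Big(\partial_t\hat\Phi_\kappa(l)\,\hat v(k)+\hat\Phi_\kappa(l)\,\hat F(k)+i\Delta\,\hat\Phi_\kappa(l)\,\hat v(k)\Big),
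\]
where
\[
\Delta=\omega(k)-\omega(k+l)+\frac{lk\,\omega'(n)}n=\int_k^{k+l}\big(\omega'(n)-\omega'(\xi)\big)d\xi-l(m+l)\frac{\omega'(n)}n.
\]
Since $\alpha\leq1$, we have $|y^\alpha-1|\leq|y-1|$ for all $y\geq0$. As $n\geq1$, this gives $|\omega'(\xi)-\omega'(n)|\leq2|\xi-n|$ for every real $\xi$. Also $\omega'(n)/n\leq2$. Therefore $|\Delta|\leq4|l|(|m|+|l|)$. Young's inequality, \eqref{Fbound} and \eqref{Phi} now imply
\[
\big\|\big(\partial_t-i\omega(n-m)\big)W_m\big\|_{L^1(I;\ell^2)}\lessapprox(1+TM_0+T|m|)\,M^{-r}Y_r.
\]
By \eqref{size}, the $m$-th term in \eqref{expand} is a wave with shift $m$ and size $\lessapprox\gamma(m)(1+T|m|)M^{-r}Y_r$. By \eqref{gamma}, the sum of these sizes is $\lessapprox M^{-r}Y_r$.

It remains to remove the shifts $|m|>N/200$. We regard these terms as waves with shift $0$. This multiplies their coefficients by $e^{it(\omega(n-m)-\omega(n))}$, whose $|\cdot|_I$ norm is $O(m^2)$. The cost is acceptable because
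\[
\sum_{|m|>N/200}|m|^3\gamma(m)\lesssim N^{-12}\sum_m|m|^{15}\gamma(m)\lessapprox N^{-12}M_0^{15}\lesssim1.
\]
This completes the proof of Proposition~\ref{decomp}.\qed

\section{The energy $\mathcal E_s(u)$ and proof of Theorem~\ref{energy}}\label{secE}

Let $\phi(\xi)=\xi|\xi|^{2s}$. On $\Gamma_p$ we define
\[
\sigma_p=\sum_{j=1}^p\phi(n_j),\qquad\Omega_p=\sum_{j=1}^p\omega(n_j).
\]
A smooth solution satisfies $\partial_t\hat u(n)=i\omega(n)\hat u(n)+in\widehat{f(u)}(n)$. After symmetrization this gives
\begin{equation}\label{dnorm}
\frac d{dt}\||D|^su\|_{L^2}^2=-i\sum_{p=3}^{d+1}\frac{2a_{p-1}}p\,\mathcal M_p(\sigma_p;u).
\end{equation}
Similarly, if $\psi$ is a symmetric function on $\Gamma_p$ of polynomial growth, then
\begin{equation}\label{dM}
\frac d{dt}\mathcal M_p(\psi;u)=i\mathcal M_p(\psi\Omega_p;u)+ip\sum_{q=2}^da_q\,\mathcal M_{p+q-1}(\psi^{[q]};u),
\end{equation}
where $\psi^{[q]}$ is the symmetrization on $\Gamma_{p+q-1}$ of
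\[
(n_1+\dots+n_q)\,\psi(n_1+\dots+n_q,n_{q+1},\dots,n_{p+q-1}).
\]
The structure of the energy is given by the next proposition.

\begin{proposition}\label{key}
Let $\frac9{10}\leq\alpha\leq2$, $2s>\max(\alpha,1)$ and $p\geq3$. There is a real, even and symmetric function $\psi_p$ on $\Gamma_p$ such that:
\begin{itemize}
\item[(i)] $|\psi_p|\lesssim(n_1^*)^{2s-\alpha}$;
\item[(ii)] $\sigma_p-\psi_p\Omega_p$ is admissible;
\item[(iii)] $\psi_p^{[q]}$ is admissible for every $q\geq2$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{energy}]
We define
\[
\mathcal R_s(u)=\sum_{p=3}^{d+1}\frac{2a_{p-1}}p\,\mathcal M_p(\psi_p;u),
\]
which is real. On $\Gamma_p$ we have $n_1^*\lesssim n_2^*$, so (i) gives $|\psi_p|\lesssim(n_1^*n_2^*)^{s-\alpha/2}$. Estimating the two factors of highest frequency in $\ell^2$ and the others in $\ell^1$, we get \eqref{Rbound}. By \eqref{dnorm} and \eqref{dM},
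\[
\frac d{dt}\mathcal E_s(u)=i\sum_{p=3}^{d+1}\frac{2a_{p-1}}p\Big(\mathcal M_p(\psi_p\Omega_p-\sigma_p;u)+p\sum_{q=2}^da_q\,\mathcal M_{p+q-1}(\psi_p^{[q]};u)\Big).
\]
All these symbols are admissible and have between $3$ and $2d$ variables. So \eqref{Gbound} follows from Proposition~\ref{multi}.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}
The following lemma produces the five factors.

\begin{lemma}\label{five}
On $\Gamma_p$ we have
\[
|\sigma_p|\lesssim(n_1^*)^{2s-\alpha}\big(|\Omega_p|+(n_4^*)^\alpha n_5^*\big).
\]
\end{lemma}

\begin{proof}
Let first $p=4$. This includes $p=3$, by adding a zero frequency. For $y>0$ set
\[
\chi(y)=\sum_{j=1}^4\operatorname{sgn}(n_j)\,(|n_j|-y)_+.
\]
By Taylor's formula,
\begin{equation}\label{taylor}
\sigma_4=2s(2s+1)\int_0^{n_1^*}\chi(y)\,y^{2s-1}dy,\qquad\Omega_4=\alpha(\alpha+1)\int_0^{n_1^*}\chi(y)\,y^{\alpha-1}dy.
\end{equation}
We claim that $\chi$ does not change sign. Up to a permutation and a global change of sign, we may assume $n_1=n_1^*$. The function $x\mapsto(x-y)_+$ is convex and vanishes at $0$. If $n_2,n_3,n_4\leq0$, its superadditivity gives $\chi(y)\geq0$. Otherwise we may assume that $n_2>0$ and $n_3,n_4<0$. Then $n_1+n_2=|n_3|+|n_4|$, and both $|n_3|$ and $|n_4|$ lie in $[n_2,n_1]$. Convexity again gives $\chi(y)\geq0$. Since $2s>\alpha$, the claim and \eqref{taylor} yield $|\sigma_4|\lesssim(n_1^*)^{2s-\alpha}|\Omega_4|$.

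Let now $p\geq5$, and order the frequencies so that $|n_j|=n_j^*$. We apply the previous bound to $(n_1,n_2,n_3,n_4+\dots+n_p)\in\Gamma_4$. By the mean value theorem, merging the last frequencies changes $\Omega_p$ by $O((n_4^*)^\alpha n_5^*)$ and $\sigma_p$ by $O((n_4^*)^{2s}n_5^*)$. The lemma follows, because $(n_4^*)^{2s-\alpha}\leq(n_1^*)^{2s-\alpha}$.
\end{proof}

Let $\lambda=\frac{2s+1}{\alpha+1}$, so that $\phi'(\xi)=\lambda|\xi|^{2s-\alpha}\omega'(\xi)$. We define
\begin{equation}\label{psi}
\psi_p=
\begin{cases}
\lambda(n_1^*)^{2s-\alpha}&\text{if }n_3^*\leq(n_1^*)^{1/4},\\
\sigma_p/\Omega_p&\text{if }n_3^*>(n_1^*)^{1/4}\text{ and }|\Omega_p|>(n_4^*)^\alpha n_5^*,\\
0&\text{otherwise}.
\end{cases}
\end{equation}
This function is real, even and symmetric, and (i) follows from Lemma~\ref{five}. Below we write $X=n_1^*$. We may assume $X\geq1$, since all the symbols vanish when $X=0$.

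\smallskip
\emph{Proof of (ii).} In the second region of \eqref{psi}, $\sigma_p-\psi_p\Omega_p=0$. In the third region, Lemma~\ref{five} bounds $\sigma_p$ by the last term in \eqref{adm}. In the first region, order the frequencies so that $|n_j|=n_j^*$, and put $y=n_1+n_2=O(n_3^*)$. Since $\phi$ and $\omega$ are odd,
\begin{align*}
\sigma_p&=\phi'(X)\,y+O\big(X^{2s-1}(n_3^*)^2+(n_3^*)^{2s+1}\big),\\
\Omega_p&=\omega'(X)\,y+O\big(X^{\alpha-1}(n_3^*)^2+(n_3^*)^{\alpha+1}\big).
\end{align*}
The leading terms cancel in $\sigma_p-\psi_p\Omega_p$. Using $n_3^*\leq X^{1/4}$ and $\alpha\geq\frac9{10}$, we obtain
\[
|\sigma_p-\psi_p\Omega_p|\lesssim X^{2s-1}(n_3^*)^2+X^{2s-\alpha}(n_3^*)^{\alpha+1}\lesssim X^{2s-\frac13}.
\]

\smallskip
\emph{Proof of (iii).} We now work on $\Gamma_{p+q-1}$. By (i) we have $|\psi_p^{[q]}|\lesssim X^{2s+1-\alpha}$. So we only need to consider the region $n_3^*<cX^{1/4}$, where $c>0$ is small in terms of $p$ and $q$. Order the frequencies as before. Then $n_1+n_2=O(n_3^*)$.

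The symbol $\psi_p^{[q]}$ is an average over the sets $E$ of $q$ indices whose frequencies are added together. If $E$ contains both of the indices $1,2$ or neither of them, then $\sum_{j\in E}n_j=O(n_3^*)$. By (i), the corresponding term is $O(X^{2s-\alpha}n_3^*)$.

Suppose that $E$ contains exactly one index $j\in\{1,2\}$. Two arguments of $\psi_p$ then have modulus $X+O(n_3^*)$, and the others have modulus at most $n_3^*$. For small $c$ this point lies in the first region of \eqref{psi}. The corresponding term is therefore
\[
\lambda X^{2s-\alpha}n_j+O(X^{2s-\alpha}n_3^*).
\]
There are as many such sets for $j=1$ as for $j=2$, and $n_1+n_2=O(n_3^*)$. Hence $|\psi_p^{[q]}|\lesssim X^{2s-\alpha}n_3^*\lesssim X^{2s-1/3}$ in this region.\qed

\section{Proof of Theorems~\ref{main} and~\ref{other}}\label{secmain}

With $C_0$ as in Theorem~\ref{energy}, we take
\[
\alpha_d=\max\Big(\frac9{10},\ 1-\frac1{100C_0},\ 1-\frac2{d+1}\Big).
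\]
Let $\alpha_d<\alpha\leq2$ and $s>s_\alpha$.

\subsection{Smooth solutions}
Let $u$ be a smooth solution on $[0,t]$ whose $H^{\alpha/2}$ norm is at most $R$. Define $\Lambda$ and $Y_\rho$ as in Section~\ref{disp}, but with suprema over $[0,t]$, and put $Z=1+Y_s$. By interpolation,
\[
Y_\rho\lesssim Z^{\frac{2\rho-\alpha}{2s-\alpha}},\qquad\tfrac\alpha2\leq\rho\leq s.
\]
Moreover $\Lambda\lesssim1+Y_\rho$ for every $\rho>\frac12$. We claim that there are $r$ satisfying \eqref{rcond} and $\nu>0$ such that
\begin{equation}\label{nu}
\Lambda^{C_0}Y_r^2\lesssim Z^{2-\nu}.
\end{equation}
\begin{itemize}
\item If $\alpha=1$, we take $\rho$ slightly above $\frac12$ and $r$ slightly above $s-\frac1{20}$. Then \eqref{nu} holds for any given $\nu<\frac1{5(2s-1)}$.
\item If $\alpha>1$, then $\Lambda\lesssim1$, and we take $r=\max(\frac\alpha2,s-\frac\delta4)<s$.
\item If $\alpha_d<\alpha<1$, then $C_0(1-\alpha)<\frac1{100}$. We take $r=s-\frac1{25}$, and we define $\rho>\frac12$ by $C_0(2\rho-\alpha)=\frac1{50}$. Then \eqref{nu} holds with $\nu=\frac7{50(2s-\alpha)}$.
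\end{itemize}
We divide $[0,t]$ into at most $1+t$ intervals of length at most $1$ and add up the bounds \eqref{Gbound}. The same can be done on any $[0,t']$ with $t'\leq t$. Since $s-\frac\alpha2\leq r$, the estimates \eqref{Rbound} and \eqref{nu} and the conservation of the $L^2$ norm give
\[
Z^2\lesssim\|u_0\|_{H^s}^2+(1+t)Z^{2-\nu}.
\]
Consequently
\begin{equation}\label{apriori}
\sup_{[0,t]}\|u\|_{H^s}\lesssim\|u_0\|_{H^s}+(1+t)^{1/\nu}.
\end{equation}
Taking $s=2$, we see that a smooth solution can be continued smoothly as long as its $H^{\alpha/2}$ norm is bounded.

\subsection{Data in $H^s$}
Let $u\in C([0,T^*);H^s)$ be a maximal solution and let $t<T^*$. Choose smooth data converging to $u_0$ in $H^s$. By the local theory, the corresponding solutions $u^j$ exist on $[0,t]$ for large $j$ and converge to $u$ in $C([0,t];H^s)$. They are bounded in $H^{\alpha/2}$, so they are smooth on $[0,t]$ by uniqueness and the previous step. In particular $u$ conserves the $L^2$ norm and $\mathcal H$.

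Assume that $\|u\|_{H^{\alpha/2}}\leq R$ on $[0,T^*)$. For large $j$ we may apply \eqref{apriori} to $u^j$ with $R+1$ in place of $R$. In the limit, $u$ satisfies \eqref{apriori} for every $t<T^*$, with a constant independent of $t$. Hence $T^*=\infty$. For $\alpha=1$ this bound is \eqref{growth}.

It remains to check the bound in $H^{\alpha/2}$ in the two particular cases. In the defocusing case the primitive of $f$ is bounded from below, so the conservation laws give the bound directly. For general $f$, the choice of $\alpha_d$ ensures that $H^{\alpha/2}\subset L^{d+1}$. On the unit ball of $H^{\alpha/2}$ we therefore have
\[
\|u\|_{L^2}^2+2\mathcal H(u)=\|u\|_{H^{\alpha/2}}^2+O\big(\|u\|_{H^{\alpha/2}}^3\big).
\]
By continuity, a solution that is initially small in $H^{\alpha/2}$ remains small.\qed

\section{Appendix}

We prove Lemma~\ref{linear}. Both estimates are known, and we recall how they follow from standard results.

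\subsection{Proof of \eqref{L6}}
For $\alpha=1$ this is Bourgain's estimate \cite{B1}. In general we use the following case of \cite[Theorem~2.2]{BD}. Let $S\subset\R^2$ be a compact $C^2$ curve with nonvanishing curvature, and let $\Sigma\subset S$ be $M^{-1}$-separated. Then for every disc $\mathcal B$ of radius $\gtrsim M^2$,
\[
\frac1{|\mathcal B|}\int_{\mathcal B}\Big|\sum_{\zeta\in\Sigma}b_\zeta e^{i\zeta\cdot z}\Big|^6dz\lesssim_\eps M^\eps\|b\|_{\ell^2}^6.
\]
We apply this to the points $(n/M,(n/M)^{1+\alpha})$ with $M\leq n\leq2M$, in the variables $z=(Mx,M^{1+\alpha}t)$. We take a disc centered at the origin, of radius $10\max(M^2,M^{1+\alpha})$. Using periodicity in $x$, we obtain
\[
\int_{-1}^1\int_\T\Big|\sum_{M\leq n\leq2M}b_ne^{i(nx+t\omega(n))}\Big|^6dx\,dt\lesssim_\eps M^{(1-\alpha)_++\eps}\|b\|_{\ell^2}^6.
\]
Negative frequencies are handled by conjugation, and the zero frequency is trivial. Summing over $O(\log2N)$ dyadic blocks gives \eqref{L6}.\qed

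\subsection{Proof of \eqref{L4}}
On $[K/2,2K]$, the second derivative of $\xi\mapsto\xi x+t\omega(\xi)$ is comparable in modulus to $\tau=|t|K^{\alpha-1}$. For $0<|t|\leq K^{-1}$ we have $K\tau\leq1$. The second derivative test of van der Corput gives
\[
\Big|\sum_{K/2\leq n\leq2K}e^{i(nx+t\omega(n))}\Big|\lesssim K\tau^{1/2}+\tau^{-1/2}\lesssim K^{\frac{1-\alpha}2}|t|^{-1/2}.
\]
The same holds for the negative frequencies. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality in time then yield \eqref{L4}, as in \cite{BGT}.\qed

\begin{thebibliography}{99}

\bibitem{ABFS} L. Abdelouhab, J. L. Bona, M. Felland, J.-C. Saut, \emph{Nonlocal models for nonlinear, dispersive waves}, Phys. D 40 (1989).

\bibitem{B1} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).

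\bibitem{B2} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996).

\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).

\bibitem{CLS} L. Campos, F. Linares, T. S. R. Santos, \emph{Large data scattering for the defocusing $k$-dispersion generalized Benjamin--Ono equation in the energy space}, arXiv:2606.06463.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$}, J. Amer. Math. Soc. 16 (2003).

\bibitem{GKT} P. G\'erard, T. Kappeler, P. Topalov, \emph{Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions}, Acta Math. 231 (2023).

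\bibitem{GLM} Z. Guo, Y. Lin, L. Molinet, \emph{Well-posedness in energy space for the periodic modified Benjamin--Ono equation}, J. Differential Equations 256 (2014).

\bibitem{HIKK} S. Herr, A. D. Ionescu, C. E. Kenig, H. Koch, \emph{A para-differential renormalization technique for nonlinear dispersive equations}, Comm. Partial Differential Equations 35 (2010).

\bibitem{Ka} T. Kato, \emph{Quasi-linear equations of evolution, with applications to partial differential equations}, Lecture Notes in Math. 448, Springer, 1975.

\bibitem{KT} C. E. Kenig, H. Takaoka, \emph{Global wellposedness of the modified Benjamin--Ono equation with initial data in $H^{1/2}$}, Int. Math. Res. Not. (2006).

\bibitem{KS} K. Kim, R. Schippa, \emph{Low regularity well-posedness for generalized Benjamin--Ono equations on the circle}, J. Hyperbolic Differ. Equ. 18 (2021).

\bibitem{KoTz} H. Koch, N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003).

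\bibitem{Mo} L. Molinet, \emph{Global well-posedness in $L^2$ for the periodic Benjamin--Ono equation}, Amer. J. Math. 130 (2008).

\bibitem{MPV} L. Molinet, D. Pilod, S. Vento, \emph{Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation}, arXiv:2506.17801.

\bibitem{MR} L. Molinet, F. Ribaud, \emph{Well-posedness in $H^1$ for generalized Benjamin--Ono equations on the circle}, Discrete Contin. Dyn. Syst. 23 (2009).

\bibitem{MT1} L. Molinet, T. Tanaka, \emph{Unconditional well-posedness for some nonlinear periodic one-dimensional dispersive equations}, J. Funct. Anal. 283 (2022).

\bibitem{MT2} L. Molinet, T. Tanaka, \emph{Refined bilinear Strichartz estimates with application to the well-posedness of periodic generalized KdV type equations}, arXiv:2207.08725.

\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{Modified energies for the periodic generalized KdV equation and applications}, arXiv preprint, July 2021.

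\bibitem{Tao} T. Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. 1 (2004).

\bibitem{Ve} S. Vento, \emph{Well-posedness for the generalized Benjamin--Ono equations with arbitrary large initial data in the critical space}, Int. Math. Res. Not. (2010).

\end{thebibliography}

\end{document}
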